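\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\re}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\la}{{\lambda}}
\newcommand{\om}{{\omega}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\head}[1]{\vskip .2in\noindent{\bf #1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf Generic $C^1$-regular Cantor sets have}
\vskip .1in
\centerline{\Large\bf arithmetic differences of minimal dimension}
\vskip .3in

\head{1. Introduction:} The arithmetic difference $K-K'=\{t\in\re\mid K\cap(K'+t)\ne\emptyset\}$ of two regular Cantor sets models the parameters at which tangencies occur in the unfolding of a homoclinic bifurcation on a surface (see [PT]). In the $C^2$ topology this set tends to be as large as possible. Newhouse ([N]) found open sets of pairs for which it contains intervals. Palis ([P]) conjectured that, generically, it has zero Lebesgue measure or contains an interval. Moreira and Yoccoz ([MY]) proved this, showing that the second alternative is typical when the Hausdorff dimensions satisfy $HD(K)+HD(K')>1$. The formula $HD(K-K')=\min\{1,HD(K)+HD(K')\}$ holds under mild explicit hypotheses ([M2], [HS]), and positive measure has recently been obtained for individual non-linear $C^2$ pairs ([ARW]).

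The $C^1$ topology behaves differently. Ures ([U]) proved that the thickness vanishes generically. Moreira ([M1]) proved that no intersection is $C^1$-stable, and that $K-K'$ generically has empty interior. (In higher dimensions $C^1$-stable intersections do exist, see [A].) As far as we know, Moreira's theorem is still the strongest result on the size of $C^1$-generic differences. It does not bound their measure or their dimension. In particular it leaves open whether they can be Cantor sets of positive measure, against the dichotomy of Palis. We determine their dimension in the following

\head{Theorem 1.} {\it For generic pairs $(K,K')$ of $C^1$-regular Cantor sets,
$$HD(K-K')=\max\{HD(K),HD(K')\}<1 .$$
In particular, $K-K'$ has zero Lebesgue measure.

More generally, fix a countable field $F\subset\re$ and $p\ge1$. For generic $p$-tuples $(K_1,\dots,K_p)$ of $C^1$-regular Cantor sets, the $F$-vector space spanned by $K_1\cup\dots\cup K_p$ has Hausdorff dimension $\max_i HD(K_i)<1$.}

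\vskip .2in

This is the least possible value, since $K-K'$ contains translates of $K$ and of $-K'$. The theorem implies Moreira's, and it proves the dichotomy of Palis in the $C^1$ topology, where the first alternative is the generic one whatever the dimensions. It also shows that the classical dimension formula fails generically, even when $HD(K)+HD(K')<1$. The word ``generic'' cannot be replaced by ``open and dense'': by Marstrand's projection theorem, the classical formula holds for $(K,\la K')$ for almost every $\la$.

The case $p=1$ says that a generic $K$ generates an additive group of dimension $HD(K)$. Under bounded distortion, on the contrary, some finite sum $K+\dots+K$ always contains an interval (see [FW] and its references). Sets whose iterated sums do not grow in dimension were constructed in [EV] and [SS], but those are not dynamically defined.

We also locate the regularity at which the phenomenon stops. For $\beta\ge0$ put $\om_\beta(t)=(1+\log^+(1/t))^{-\beta}$. Let $\cK^\beta$ be the closure of the $C^\infty$-regular Cantor sets in the norm which controls the defining map in $C^1$ and its derivative with modulus of continuity $\om_\beta$ (see Section 2). Then $\cK^0$ is the space of all $C^1$-regular Cantor sets, and the topology gets finer as $\beta$ grows.

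\head{Theorem 2.} {\it (a) If $0\le\beta<1$, generic pairs in $\cK^\beta\times\cK^\beta$ satisfy $HD(K-K')=\max\{HD(K),HD(K')\}<1$. In particular, the disjoint pairs are open and dense.

(b) If $\beta>1$, there is a non-empty open set of pairs in $\cK^\beta\times\cK^\beta$ for which $K-K'$ contains a fixed interval. In particular, there are stable intersections.}

\vskip .2in

Part (b) is Newhouse's argument, included to show that the exponent $1$ is sharp. We do not decide the critical case $\beta=1$.

The main point of the proofs is that, near a non-preperiodic point, a bi-Lipschitz change of the gaps, however large its constant, costs arbitrarily little in the $C^1$ topology. We use this to move small pieces of the Cantor sets into one set with restricted digits, whose sums hardly grow. Different choices of pieces are treated at different scales, which Hausdorff dimension allows.

Several ingredients have predecessors. Spreading a distortion over many disjoint iterates is the idea of Lemma 1 of [M1], where it enlarges one gap; we do it along a Rokhlin tower, as in [AB]. Defining a map by prescribing gap lengths goes back to Denjoy and to Bowen ([B]). Our Lemma 3 is an order-preserving variant of the embeddings of [MS], and restricted digits and separated scales appear in [EV] and [SS]. Lemma 6 is a quantitative form of Krieger's marker lemma ([K]), proved with the symmetry-breaking methods of [L] and [AGLP].

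\head{2. Proofs of the results:}

\vskip .1in

A {\it regular Cantor set} is given by disjoint compact intervals $I_1,\dots,I_r$, with union $I$, and a $C^1$ map $\psi$ defined near $I$, with $|\psi'|>1$, which sends each $I_j$ onto the convex hull of some of the $I_s$. The set itself is $K=\bigcap_{n\ge0}\psi^{-n}(I)$, and one requires that $\psi^n(K\cap I_j)=K$ for all $j$ and all large $n$. It is {\it $C^k$-regular} if $\psi$ is $C^k$.

Parametrize each $I_j$ affinely by $[0,1]$. A regular Cantor set with given combinatorics is then described by $2r$ endpoints and $r$ functions on $[0,1]$. We measure these functions by
$$\|g\|_\beta=\|g\|_{C^1}+\sup_{x\ne y}\frac{|g'(x)-g'(y)|}{\om_\beta(|x-y|)},$$
and $\cK^\beta$ consists of the regular Cantor sets which are limits of $C^\infty$ ones in this norm. For each combinatorics it is an open subset of a Banach space. {\it Generic} means belonging to a residual set. Since $\sup_t\min\{a,t\}/\om_\beta(t)\to0$ as $a\to0$, we have:

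\begin{itemize}
\item[$(*)$] a sequence which converges in $C^1$ and has uniformly Lipschitz derivatives converges for $\|\cdot\|_\beta$.
\end{itemize}

The {\it intervals of order $n$} are the components of $\bigcap_{j=0}^n\psi^{-j}(I)$, and intervals of any order are called {\it intervals of the construction}. Let $\cG$ be the set of {\it gaps}, that is, of bounded components of $\re\setminus K$. A gap has order $0$ if it is not contained in $I$. Otherwise $\psi G$ is a gap, and we set $\ord G=\ord\psi G+1$. Thus the gaps of order greater than $n$ are those contained in intervals of order $n$.

The letters $C,c$ denote positive constants which depend only on the data fixed at the start of an argument. There are at most $r^{n+1}$ intervals of order $n$, each of length at most $Ce^{-cn}$. A gap of order $n$ has length at least $e^{-C(n+1)}$.

We use the following known facts. The function $HD$ is continuous in the $C^1$ topology, because the conjugacy between nearby sets and its inverse are H\"older with exponents close to $1$ (see [PV], [M1]). If $K$ is $C^2$-regular, then ([PT], Chapter 4) $0<HD(K)<1$, the gaps adjacent to an interval $J$ of the construction have length at least $c|J|$, and $K$ carries a measure for which every ball of radius $t\le1$ centred in $K$ has mass comparable to $t^{HD(K)}$. In particular $HD(K)<1$ is an open and dense condition in $\cK^\beta$.

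Let $K$ be $C^2$-regular with $HD(K)\le d<1$. By the last fact,
\begin{equation}\label{sep}
\begin{gathered}
\text{a $\delta$-separated subset of $K$ of diameter at most $\ell$, where $\ell\ge\delta$,}\\
\text{has at most $C(\ell/\delta)^d$ points.}
\end{gathered}
\end{equation}
An interval of length $\ell$ with endpoints in $K$ and no gap of length $\ge\delta$ contains $\ell/2\delta$ or more $\delta$-separated points of $K$. Hence
\begin{equation}\label{por}
\text{such an interval has length at most $C\delta$.}
\end{equation}
By \eqref{sep}, the $\delta$-neighbourhood of $K$ has measure at most $C\delta^{1-d}$ for small $\delta$. So $K$ has measure zero, and
\begin{equation}\label{tail}
\text{the gaps of order greater than $n$ have total length at most $Ce^{-cn}$.}
\end{equation}

Let $\cH^s_\infty(E)$ be the infimum of $\sum|U_i|^s$ over the countable coverings of $E$ by open intervals. For compact $E$, the inequality $\cH^s_\infty(E)<\eta$ persists under small changes of $s$, and of $E$ in the Hausdorff metric. So, if $E=\la_1K_{i_1}+\dots+\la_mK_{i_m}$ and $d=\max_iHD(K_i)$, the condition
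\begin{equation}\label{open}
\cH^{d+1/k}_\infty(E)<1/k
\end{equation}
on $(K_1,\dots,K_p)$ is $C^1$-open for each $k\ge1$. If it holds for all $k$, then $HD(E)\le d$. Our task is to prove that \eqref{open} is a dense condition.

We call $K$ {\it affine} if $\psi$ is $C^\infty$ and, near $K$, its derivative is locally constant with values in $\pm2^{\Q}$. In this case we fix $n_0$ such that $\psi'$ is constant near each interval of order $n_0$.

\head{Lemma 1.} {\it The affine Cantor sets are dense in $\cK^\beta$.}

\head{Proof:} We may start from a $C^\infty$ map $\psi$. Enlarge each interval $J$ of order $n$ by $c|J|$ on both sides, with $c$ so small that the enlarged intervals $J^*$ are disjoint. Let $\zeta_J$ be a smooth function supported in $J^*$ and equal to $1$ near $J$, with $|\zeta_J^{(k)}|\le C|J|^{-k}$ for $k\le2$. Let $\ell_J$ be the affine map which agrees with $\psi$ on $\partial J$. On $J^*$ we have $|(\ell_J-\psi)^{(k)}|\le C|J|^{2-k}$ for $k\le2$. By $(*)$, the maps $\psi_n=\psi+\sum_J\zeta_J(\ell_J-\psi)$ converge to $\psi$ for $\|\cdot\|_\beta$. For large $n$ the map $\psi_n$ is expanding, has the same intervals of order $n$ as $\psi$, and is affine near each of them.

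Fix such an $n$ and add $\sum_Jt_J\,x\,\zeta_J(x)$ to $\psi_n$, with very small numbers $t_J$ which bring the slopes into $\pm2^{\Q}$. The endpoints of the $I_j$ are preperiodic, and their continuations bound a Markov partition for the new map. If the $t_J$ are small enough, the new Cantor set is $C^2$-close to that of $\psi_n$, and it lies in the interior of the region where some $\zeta_J$ equals $1$. $\qed$

\vskip .2in

Let $K$ be affine. To a function $u:\cG\to(-\infty,0]$ we associate the map
$$h_u(x)=x-\sum_{G\in\cG}(1-e^{u(G)})\,|G\cap(-\infty,x]| ,$$
which multiplies the length of each gap $G$ by $e^{u(G)}$. It is a $1$-Lipschitz increasing homeomorphism of $\re$. For $x<y$ in $K$ we have
$$h_u(y)-h_u(x)=\sum_{G\subset[x,y]}e^{u(G)}|G| .$$
This formula has the following consequence. Let $J$ be an interval of order at least $j$, on which $\psi^j$ is affine with slope $\Lambda$. Suppose that $w(G)=v(\psi^jG)+\gamma$ for all gaps $G\subset J$, where $\gamma$ is a constant. Then
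\begin{equation}\label{pull}
h_w(K\cap J)\ \text{ is contained in a translate of }\ e^\gamma\Lambda^{-1}h_v(K).
\end{equation}

Given $\beta$, we say that $u:\cG\to(-\infty,0]$ is {\it $(\ve,N)$-admissible} if it vanishes on the gaps of order at most $N$, and
$$|u(G)-u(\psi G)|\le\ve\,(\ord G)^{-\beta}\qquad\text{whenever }\ord G\ge1 .$$
The next lemma turns such functions into small perturbations. Note that the size of $u$ itself plays no role in it.

\head{Lemma 2.} {\it Let $0\le\beta<1$, let $K$ be affine, and let $\mathcal V$ be a neighbourhood of $K$ in $\cK^\beta$. There are $\ve>0$ and $N$ such that, for every finitely supported $(\ve,N)$-admissible $u$, the set $h_u(K)$ is a regular Cantor set in $\mathcal V$ with the same Hausdorff dimension as $K$.}

\head{Proof:} Take $\ve\le1$ and $N\ge n_0$. The map $h=h_u$ is piecewise affine with finitely many pieces, so it preserves dimension. Except at finitely many points of $h(I)$, the derivative of $g=h\circ\psi\circ h^{-1}$ is
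$$g'=\psi'\circ h^{-1}+\sum_Ga_G{\bf 1}_{h(G)},\qquad a_G=\psi'|_G\cdot\big(e^{u(\psi G)-u(G)}-1\big).$$
The sum is finite. It involves only gaps of order greater than $N$, and $\psi'$ is constant on each of these.

Fix a smooth function $\phi$ with compact support in $(0,1)$ and integral $1$. Let $\phi_G$ be its composition with the increasing affine map from $h(G)$ onto $(0,1)$. Since $\phi_G$ and ${\bf 1}_{h(G)}$ have the same integral, there is a map $\tilde\psi$ on $h(I)$ which equals $g$ outside these finitely many gaps and satisfies
$$\tilde\psi'=\psi'\circ h^{-1}+\sum_Ga_G\phi_G .$$

The first term is constant near $h(J)$ for each interval $J$ of order $n_0$. On the image of each gap of order at most $n_0$ it is a translate of $\psi'$. So it is smooth, with a Lipschitz constant independent of $u$. Also $|h(x)-x|\le Ce^{-cN}$ by \eqref{tail}. By $(*)$, the contribution of this term to the distance between $\tilde\psi$ and $\psi$ tends to $0$ as $N\to\infty$, uniformly in $u$.

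For the second term, let $\ord G=n$. Then $|a_G|\le C\ve n^{-\beta}$. Moreover $u(G)\ge-n$, so $|h(G)|\ge e^{-Cn}$ and $|a_G|\le C\ve\,\om_\beta(|h(G)|)$. As $t/\om_\beta(t)$ is increasing, for $x,y$ in the closure of $h(G)$ we get
$$|a_G|\,|\phi_G(x)-\phi_G(y)|\le C\ve\,\om_\beta(|h(G)|)\frac{|x-y|}{|h(G)|}\le C\ve\,\om_\beta(|x-y|).$$
The gaps are disjoint and $\phi_G$ vanishes at the ends of $h(G)$. Hence the whole sum is bounded by $C\ve$ and has modulus of continuity $C\ve\,\om_\beta$.

So, for small $\ve$ and large $N$, the map $\tilde\psi$ is smooth, expanding and as close to $\psi$ as we wish. It agrees with $g$ on $h(K)$ and maps each gap $h(G)\subset h(I)$ onto $h(\psi G)$. Therefore the Cantor set which it defines is $h(K)$. $\qed$

\vskip .2in

We now describe the shape that we want to give to small pieces of $K$.

\head{Lemma 3.} {\it Let $K$ be affine with $HD(K)\le d<1$. Let $C_0$ be a large constant, let $b$ be any sufficiently large integer, and put
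$$A=\lfloor C_0b^d\rfloor,\qquad D=\Big\{\sum_{k\ge1}a_kb^{-k}\ \Big|\ a_k\in\{0,1,\dots,A\}\Big\}.$$
For every $\rho>0$ there is $v:\cG\to[-\log 2b,0]$ such that $h_v(K)$ is covered by finitely many translates of $\rho D$.}

\head{Proof:} The set $bD$ is a finite union of translates of $D$. So we may multiply $\rho$ by a power of $b$ and assume that $\rho\ge\operatorname{diam}K$. For $k\ge0$, remove from the convex hull of $K$ all gaps of length at least $\rho b^{-k}$, and call the remaining components {\it blocks of level $k$}. There is one block of level $0$. By \eqref{por}, a block of level $k-1$ has length at most $C\rho b^{1-k}$. By \eqref{sep}, it contains at most $C_0b^d$ blocks of level $k$, where $C_0$ does not depend on $b$, $\rho$ or $k$. Number these blocks $0,1,2,\dots$ from left to right. For $x\in K$ let $a_k(x)$ be the number of the block of level $k$ containing $x$, and put
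$$\Phi(x)=\rho\sum_{k\ge1}a_k(x)b^{-k}\in\rho D .$$
Take $b$ so large that $A\le(b-1)/2$. Then $\sum_{j>k}a_j(x)b^{-j}\le b^{-k}/2$, so the continuous map $\Phi$ is strictly increasing.

Let $G=(x,y)$ be a gap, with $\rho b^{-k}\le|G|<\rho b^{1-k}$. Then $a_j(x)=a_j(y)$ for $j<k$, $a_k(y)=a_k(x)+1$, and $a_j(y)=0$ for $j>k$. Thus $\rho b^{-k}/2\le\Phi(y)-\Phi(x)\le\rho b^{-k}$. So we may write $\Phi(y)-\Phi(x)=e^{v(G)}|G|$ with $-\log2b\le v(G)\le0$. Since $\Phi(K)\subset\rho D$ has measure zero, the distance between two of its points is the total length of the gaps between them. Hence $\Phi-h_v$ is constant on $K$. $\qed$

\vskip .2in

Sums of copies of $D$ are small. If $q_1,\dots,q_m$ are integers with $\sum|q_i|\le Q$, then $q_1D+\dots+q_mD$ is contained in
$$E_Q=\Big\{\sum_{k\ge1}c_kb^{-k}\ \Big|\ c_k\in\Z,\ |c_k|\le QA\Big\}.$$
For every $k$, this set is covered by $(2QA+1)^k$ intervals of length $O(b^{-k})$. So its limit capacity (upper box dimension) satisfies
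\begin{equation}\label{cap}
\overline{\dim}_BE_Q\le\frac{\log(2QA+1)}{\log b}\longrightarrow d\qquad\text{as $b\to\infty$, for fixed $Q$.}
\end{equation}

The functions of Lemma 3 are far from admissible, and we correct this along a tower. A finite union $B$ of intervals of the construction is an {\it $M$-base} if $\psi^j(B\cap K)\cap B=\emptyset$ for $1\le j\le3M$.

\head{Lemma 4.} {\it Let $B$ be an $M$-base and $v:\cG\to[-T,0]$. There is $w:\cG\to[-T,0]$ such that $|w(G)-w(\psi G)|\le T/M$ for all gaps of positive order, and $w(G)=v(\psi^jG)$ whenever $M\le j\le2M$ and $\psi^jG\subset B$.}

\head{Proof:} Say that $G$ has {\it height} $j$ if $0\le j\le\min\{3M,\ord G\}$ and $\psi^jG\subset B$. A gap has at most one height, as one sees by looking at its endpoints. Put $\chi(j)=\min\{j/M,\,1,\,3-j/M\}$. Define $w(G)=\chi(j)v(\psi^jG)$ if $G$ has height $j$, and $w(G)=0$ if it has no height.

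If $G$ has height $j\ge1$, then $\psi G$ has height $j-1$, and $|w(G)-w(\psi G)|\le|\chi(j)-\chi(j-1)|\,T\le T/M$. If $G$ has height $0$ or no height, then $\psi G$ has height $3M$ or no height, and $w(G)=w(\psi G)=0$. $\qed$

\vskip .2in

For the next lemma and the proof of Theorem 1 we take $\beta=0$. Let $K_1,\dots,K_p$ be affine and $d=\max_iHD(K_i)$. We regard their disjoint union $X$ as a single system with map $\psi$. A function $u$ on the gaps of $X$ defines one homeomorphism for each $K_i$, and we denote all of them by $h_u$.

Given $\ve$ and $N$, let $\cU$ be the set of all $(\ve,N)$-admissible functions, with the topology of pointwise convergence. Its elements satisfy $-\ve\ord G\le u(G)\le0$, so $\cU$ is compact and metrizable. By \eqref{tail}, $h_u$ depends continuously on $u$ in the uniform norm. The finitely supported functions are dense in $\cU$. Indeed, if $u\in\cU$, then $\max\{u(G),-\ve(n-\ord G)^+\}$ defines an element of $\cU$ which equals $u$ in orders at most $n/2$ and vanishes in orders at least $n$.

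\head{Lemma 5.} {\it Let $s>d$, let $\la_1,\dots,\la_m$ be non-zero real numbers, and let $x_1,\dots,x_m\in X$ be distinct non-preperiodic points. There are intervals of the construction $J_i\ni x_i$ such that, for a residual set of $u\in\cU$,
$$\cH^s_\infty\big(\la_1h_u(X\cap J_1)+\dots+\la_mh_u(X\cap J_m)\big)=0 .$$}

\head{Proof:} For any choice of the $J_i$ this condition defines a $G_\delta$ subset of $\cU$, so we only need density.

Group the $x_i$ into classes, two points being in the same class when their forward orbits meet. In each class choose a point common to all the orbits. This gives points $y_i=\psi^{k_i}(x_i)$ such that any two of them either coincide or have disjoint forward orbits. Choose $\gamma_i\in[-\ve/2,0]$ for which the following numbers are rational, and write them with a common denominator:
$$\frac{\la_ie^{\gamma_i}}{(\psi^{k_i})'(x_i)}=\frac{q_i}{q}.$$
Let $Q=\sum|q_i|$. By \eqref{cap} we can fix $b$ such that Lemma 3 applies to all of $K_1,\dots,K_p$ with the same set $D$, and $\overline{\dim}_BE_Q<s$. Put $T=\log2b$, and take an integer $M\ge\max\{2T/\ve,k_1,\dots,k_m\}$.

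The points $z_i=\psi^M(y_i)$ are not periodic, and distinct ones have disjoint forward orbits. So we can surround the distinct ones by disjoint intervals of the construction $B_{z_i}$ whose union $B$ is an $M$-base. On the gaps in $B_{z_i}$, let $v$ be the function given by Lemma 3 for the Cantor set containing $z_i$ and for $\rho=|(\psi^M)'(y_i)|$. This is consistent, since $z_i=z_{i'}$ only if $y_i=y_{i'}$. Put $v=0$ on the other gaps, and let $w$ be given by Lemma 4.

Choose disjoint intervals of the construction $J_i\ni x_i$, so small that $\psi^{k_i+M}$ maps $J_i$ affinely into $B_{z_i}$. Let $w^*=w+\gamma_i$ on the gaps in $J_i$, and $w^*=w$ on all other gaps. The function $w^*$ is bounded and non-positive, and $|w^*(G)-w^*(\psi G)|\le T/M+\ve/2\le\ve$. Since $M\le k_i+M\le2M$, we have $w^*(G)=v(\psi^{k_i+M}G)+\gamma_i$ for $G\subset J_i$. By \eqref{pull} and the choice of $\rho$,
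\begin{equation}\label{model}
\la_ih_{w^*}(X\cap J_i)\ \text{ is covered by finitely many translates of }\pm(q_i/q)D .
\end{equation}

Now let $u_0\in\cU$ be finitely supported. For $n$ larger than $N$ and than the orders of the gaps in its support, put
$$u_n(G)=u_0(G)+\max\{w^*(G),\,-\ve(\ord G-n)^+\}.$$
The first summand vanishes in orders at least $n$, and the second in orders at most $n$. Each of them varies by at most $\ve$ between $G$ and $\psi G$. Hence $u_n\in\cU$, and $u_n\to u_0$. As $w^*$ is bounded, $u_n=w^*$ except on finitely many gaps. So $h_{u_n}-h_{w^*}$ takes only finitely many values on $X$, and \eqref{model} holds for $h_{u_n}$ too. Therefore $\sum_i\la_ih_{u_n}(X\cap J_i)$ is covered by finitely many translates of $q^{-1}E_Q$, and has dimension less than $s$. $\qed$

\head{Proof of Theorem 1.} The span of $K_1\cup\dots\cup K_p$ is a countable union of sets $E=\la_1K_{i_1}+\dots+\la_mK_{i_m}$ with $\la_j\in F$. So it suffices to show that \eqref{open} is dense for each such expression and each $k$. By Lemma 1 we may start from an affine tuple. Given a neighbourhood of it, take $\ve$ and $N$ as in Lemma 2, and let $s=d+1/k$.

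Apply Lemma 5 to all finite sequences of non-zero coefficients in $F$ and of distinct non-preperiodic points. There are only countably many sequences of coefficients and of intervals of the construction, so only countably many residual sets arise. Choose $u\in\cU$ in all of them.

Let $S$ be the $F$-span of the points $h_u(x)$ with $x\in X$ not preperiodic. Every non-zero element of $S$ can be written with distinct points $x$ and non-zero coefficients. It therefore lies in one of the countably many null sets provided by Lemma 5, and so $\cH^s_\infty(S)=0$. There are only countably many preperiodic points. Hence the $F$-span of $h_u(X)$ is a countable union of translates of $S$, and in particular
$$\cH^s_\infty\big(\la_1h_u(K_{i_1})+\dots+\la_mh_u(K_{i_m})\big)=0 .$$
If we replace $u$ by a sufficiently close finitely supported $\tilde u\in\cU$, this quantity remains smaller than $1/k$. By Lemma 2, the tuple $(h_{\tilde u}(K_1),\dots,h_{\tilde u}(K_p))$ lies in the given neighbourhood and has the same $d$. So it satisfies \eqref{open}.

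Thus, generically, the span has dimension at most $d$, and $d<1$. It contains each $K_i$, so its dimension is exactly $d$. Taking $p=2$ and $F=\Q$ gives $HD(K-K')\le d$, and the opposite inequality is trivial. $\qed$

\vskip .2in

When $\beta>0$, a tower of height $M$ can only be used on gaps of order up to about $M^{1/\beta}$. So we can no longer treat small neighbourhoods one at a time. Instead we cover almost all of $K$ by a bounded number of towers, whose bases have order only slightly larger than $M$.

\head{Lemma 6.} {\it Let $K$ be a regular Cantor set, let $M$ be large, and put $L=M\lceil\log M\rceil^2$. There are $M$-bases $B_0,\dots,B_7$, which are unions of intervals of order $2L$, and a set $Z\subset K$, covered by $e^{o(L)}$ intervals of order $L$, with the following property. For each $x\in K\setminus Z$ there are $i\le7$ and $j\in[M,2M]$ such that $\psi^j(x)\in B_i$.}

\head{Proof:} Let $\xi_0,\xi_1,\ldots\in\{0,\dots,r-1\}$ be the itinerary of $x\in K$, and put $m_k=\sum_{j<L}\xi_{k+j}r^j$. Call a position $k\ge0$ a {\it candidate} if $m_k\ne m_{k+j}$ for $1\le j\le3M$. The product of these $3M$ differences is then non-zero and has at most $3ML\log_2r$ prime divisors. For large $M$, this is less than the number of primes up to $M^3$. Let $\pi_k\le M^3$ be the least prime which does not divide the product, and give $k$ the {\it colour} $(\pi_k,\,m_k\bmod\pi_k)$. Two distinct candidates at distance at most $3M$ have different colours. Encode the colours by strings of $\nu=\lceil6\log_2M\rceil$ bits.

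We thin out the candidates in $\nu$ rounds. In round $t$ we discard every remaining candidate whose $t$-th bit is $1$ and which is within $3M$ of a remaining candidate whose $t$-th bit is $0$. Call the final survivors {\it primary}. They are more than $3M$ apart, because the colours of nearby candidates differ in some bit. A candidate discarded in some round is within $3M$ of one which survives that round. So every candidate is within $R=3\nu M$ of a primary position. Whether $k\ge R$ is primary is decided by $\xi_{k-R},\dots,\xi_{k+R+3M+L}$, through a rule independent of $k$.

Put $R'=R+3M$. Call $k\ge R'$ {\it secondary} if there is no primary position in $[k-3M,k]$, and the first primary position $k'>k$ exists and satisfies $k'-k\le2R$ and $k'\equiv k\pmod{4M}$. Call $k\ge R'$ {\it marked} if it is primary or secondary. Marked positions are more than $3M$ apart: this is clear unless both are secondary, and two secondary positions within $3M$ would have the same $k'$, which is impossible. Whether $k$ is marked is decided by $\xi_{k-R'},\dots,\xi_{k+3R+3M+L}$, again through a rule independent of $k$.

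Since $R=o(L)$, the points $x$ for which $R'+iM$ is marked, where $0\le i\le7$, form the intersection of $K$ with a union $B_i$ of intervals of order $2L$. We have $\psi^j(x)\in B_i$ exactly when $R'+iM+j$ is marked for $x$. In particular $B_i$ is an $M$-base.

Put $k_0=R'+M$, and let $Z$ be the set of $x$ for which $k_0+R$ is not a candidate. If $x\notin Z$, the first primary position $k'\ge k_0$ satisfies $k'\le k_0+2R$. Either $k'\le k_0+8M$, or the position in $(k_0+3M,k_0+7M]$ congruent to $k'$ modulo $4M$ is secondary. In both cases some position in $[R'+M,R'+9M]$ is marked. It can be written as $R'+iM+j$ with $0\le i\le7$ and $M\le j\le2M$, as required.

If $x\in Z$, there is $j\le3M$ such that $\xi_{l+j}=\xi_l$ for $k_0+R\le l<k_0+R+L$. So $\xi_0,\dots,\xi_L$ are determined by $j$ and by the first $k_0+R+3M=o(L)$ symbols. This leaves $e^{o(L)}$ possibilities. $\qed$

\head{Proof of Theorem 2.} (a) We show that \eqref{open}, with $E=K-K'$, is dense in $\cK^\beta\times\cK^\beta$. Start from an affine pair and a neighbourhood of it, and let $\ve$ be given by Lemma 2 for both sets. Let $r$ bound the number of Markov intervals of each. Put $d=\max\{HD(K),HD(K')\}$ and $s=d+1/k$, and fix $\sigma\in(d,s)$.

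The slopes of the two maps near the Cantor sets lie in $\pm2^{\Z/m}$ for some integer $m$. Fix $b=2^a$ so large that Lemma 3 applies to both sets with the same $D$, and $\overline{\dim}_BE_2<\sigma$. Put $T=\log2b$ and $P=\{2^{l/m}\mid0\le l<am\}$. For each $\rho\in P$, fix a function $v_\rho$ given by Lemma 3 for $K$. Fix also $\kappa\in(\beta,1)$.

Let $N$ be a large integer, on which no constant below depends. Apply Lemma 6 to $K$ with $M=\lceil N^\kappa\rceil$, and note that $L=o(N)$. Say that an interval $J$ of order at least $N$ has {\it type} $(i,\rho)\in\{0,\dots,7\}\times P$ if, for some $j\in[M,2M]$, the map $\psi^j$ sends $J$ affinely into $B_i$ with slope $\pm\rho b^l$, where $l\ge0$ is an integer. Since $N\ge2M+\max\{2L,n_0\}$, for each $x\in K\setminus Z$ there is a type shared by all the intervals of order at least $N$ containing $x$.

Let $w_{i,\rho}$ be given by Lemma 4 for $B_i$ and $v_\rho$. By \eqref{pull} and the inclusion $b^{-l}D\subset D$, if $J$ has type $(i,\rho)$ then
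\begin{equation}\label{type}
h_{w_{i,\rho}}(K\cap J)\ \text{ is covered by at most $C$ translates of }\pm D .
\end{equation}
We make the same construction for $K'$, and use primes for the resulting objects.

There are $\tau=(8am)^2$ pairs formed by a type for $K$ and a type for $K'$. Number them $t=1,\dots,\tau$, and let $w_t,w'_t$ be the corresponding functions. We give each pair its own range of orders. Let $\Theta\ge4$ be an integer, to be chosen independently of $N$, and put
$$N_t=\Theta^tN,\qquad\theta_t(n)=\min\Big\{1,\ \frac1M\operatorname{dist}\big(n,\,\re\setminus(N_{t-1},N_t)\big)\Big\},$$
$$u(G)=\sum_{t=1}^\tau\theta_t(\ord G)\,w_t(G).$$
Define $u'$ in the same way. These functions are supported in orders between $N$ and $N_\tau$. Only one $\theta_t$ can be non-zero at two consecutive integers, so $|u(G)-u(\psi G)|\le2T/M$. This difference vanishes when $\ord G>N_\tau$. Since $\kappa>\beta$, we have $2T/M\le\ve N_\tau^{-\beta}$ for large $N$. Thus $u$ and $u'$ are $(\ve,N)$-admissible. By Lemma 2, for large $N$ the pair $(h_u(K),h_{u'}(K'))$ lies in the given neighbourhood and has the same $d$.

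It remains to show that $\cH^s_\infty(h_u(K)-h_{u'}(K'))\to0$ as $N\to\infty$. Let $J,J'$ be intervals of order $2N_{t-1}$ whose types form the $t$-th pair. We have $u=w_t$ on the gaps in $J$ of order at most $N_t/2$. By \eqref{tail}, $h_u-h_{w_t}$ varies by at most $\delta_t=Ce^{-cN_t/2}$ on $J$, and the same holds on $J'$. By \eqref{type}, the set $h_u(K\cap J)-h_{u'}(K'\cap J')$ lies within $2\delta_t$ of at most $C$ translates of $E_2$. So it is covered by $C\delta_t^{-\sigma}$ intervals of length $\delta_t$. There are at most $r^{4N_{t-1}+2}$ such pairs $(J,J')$. Hence
$$\cH^s_\infty\big(h_u(K\setminus Z)-h_{u'}(K'\setminus Z')\big)\le C\sum_{t=1}^\tau\exp\Big(\big(4\log r-\tfrac12c(s-\sigma)\Theta\big)N_{t-1}\Big).$$
We choose $\Theta$ so that the exponent is negative. The right-hand side then tends to $0$.

Finally, $h_u$ and $h_{u'}$ are $1$-Lipschitz. So $h_u(Z)$ is covered by $e^{o(L)}$ intervals of length $\delta=Ce^{-cL}$ and, by \eqref{sep}, $h_{u'}(K')$ is covered by $C\delta^{-d}$ such intervals. Therefore
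$$\cH^s_\infty\big(h_u(Z)-h_{u'}(K')\big)\le e^{o(L)}\delta^{s-d}\longrightarrow0,$$
and likewise for $h_u(K)-h_{u'}(Z')$. This proves that \eqref{open} is dense, and the dimension formula follows.

Disjointness is an open condition. It is dense because, for a generic pair, there are arbitrarily small $t\notin K-K'$, and then $K\cap(K'+t)=\emptyset$.

\vskip .1in

(b) Let $K_0$ be the Cantor set defined by the increasing affine maps from $[0,2/5]$ and $[3/5,1]$ onto $[0,1]$, and let $\eta>0$ be small. If $K$ is close enough to $K_0$ in $\cK^\beta$, then $\psi'\ge2$, and $\log\psi'$ has modulus of continuity $\eta\,\om_\beta$ on each Markov interval. So, for every $n$, the function $\log(\psi^{n+1})'$ varies by at most $\eta\sum_{j\ge0}\om_\beta(2^{-j})$ on each interval of order $n$. The series converges because $\beta>1$. Hence, for small $\eta$, each interval of the construction splits into two intervals and a gap in proportions close to $2:1:2$. Thus $K$ has thickness greater than $1$.

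Newhouse's gap lemma ([N]; [PT], Chapter 4) says that two Cantor sets intersect if the product of their thicknesses exceeds $1$ and their convex hulls overlap without either containing the other. For $K,K'$ close to $K_0$, it applies to $K$ and $K'+t$ for all $t\in[1/4,3/4]$. So $K-K'\supset[1/4,3/4]$, and the pair $(K_0,K_0+1/2)$ has stable intersection. $\qed$

\head{References}

{\small
\begin{itemize}
\setlength{\itemsep}{0pt}

\item[{[A]}] M. Asaoka, Stable intersection of Cantor sets in higher dimension and robust homoclinic tangency of the largest codimension, Trans. Amer. Math. Soc. 375 (2022), 873--908.

\item[{[AB]}] A. Avila and J. Bochi, A generic $C^1$ map has no absolutely continuous invariant probability measure, Nonlinearity 19 (2006), 2717--2725.

\item[{[AGLP]}] B. Awerbuch, A. Goldberg, M. Luby and S. Plotkin, Network decomposition and locality in distributed computation, Proc. 30th FOCS (1989), 364--369.

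\item[{[ARW]}] A. Algom, F. Rodriguez Hertz and Z. Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

\item[{[B]}] R. Bowen, A horseshoe with positive measure, Invent. Math. 29 (1975), 203--204.

\item[{[EV]}] P. Erd\H os and B. Volkmann, Additive Gruppen mit vorgegebener Hausdorffscher Dimension, J. Reine Angew. Math. 221 (1966), 203--208.

\item[{[FW]}] D.-J. Feng and Y.-F. Wu, On arithmetic sums of fractal sets in $\re^d$, arXiv:2006.12058.

\item[{[HS]}] M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, Ann. of Math. 175 (2012), 1001--1059.

\item[{[K]}] W. Krieger, On the subsystems of topological Markov chains, Ergodic Theory Dynam. Systems 2 (1982), 195--202.

\item[{[L]}] N. Linial, Locality in distributed graph algorithms, SIAM J. Comput. 21 (1992), 193--201.

\item[{[M1]}] C. G. Moreira, There are no $C^1$-stable intersections of regular Cantor sets, Acta Math. 206 (2011), 311--323; arXiv:0901.3131.

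\item[{[M2]}] C. G. Moreira, Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps, Math. Z. 303 (2023).

\item[{[MS]}] P. Mattila and P. Saaranen, Ahlfors--David regular sets and bilipschitz maps, Ann. Acad. Sci. Fenn. Math. 34 (2009), 487--502.

\item[{[MY]}] C. G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, Ann. of Math. 154 (2001), 45--96.

\item[{[N]}] S. Newhouse, Nondensity of Axiom A(a) on $S^2$, Proc. Sympos. Pure Math. 14 (1970), 191--202.

\item[{[P]}] J. Palis, Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets, Contemp. Math. 58, III (1987), 203--216.

\item[{[PT]}] J. Palis and F. Takens, {\it Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\item[{[PV]}] J. Palis and M. Viana, On the continuity of Hausdorff dimension and limit capacity for horseshoes, Lecture Notes in Math. 1331 (1988), 150--160.

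\item[{[SS]}] J. Schmeling and P. Shmerkin, On the dimension of iterated sumsets, arXiv:0906.1537.

\item[{[U]}] R. Ures, Abundance of hyperbolicity in the $C^1$ topology, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 747--760.

\end{itemize}
}

\end{document}
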